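\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dav}{d_{\mathrm{av}}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title{Uniqueness of the dispersion managed soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gabitov--Turitsyn equation with Kerr nonlinearity, two-step dispersion map and zero average dispersion has exactly one ground state of each mass, up to symmetries. It is nondegenerate and even, which proves a conjecture of Herr, Hundertmark, Marzuola and Van Hoose. Uniqueness persists for positive average dispersion that is small compared with the mass. In both cases the soliton itself, and not only the set of ground states, is orbitally stable.
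\end{abstract}
\maketitle

\section{Introduction}
\subsection{The variational problem}
We determine the set of ground states of the dispersion managed nonlinear Schr\"odinger equation
\begin{equation}\label{eq:GT}
i\partial_tu+\dav\partial_x^2u+\int_0^1T_r^{-1}\big(|T_ru|^2T_ru\big)\,dr=0,\qquad T_r=e^{ir\partial_x^2},
\end{equation}
on $\R$, for zero and for small positive average dispersion $\dav$. This is the standard averaged model for a fiber with strong two-step dispersion management \cite{GT,TBF}. With $\|\cdot\|$ the $L^2$ norm, its energy is
\[
E(f)=\frac{\dav}2\|f'\|^2-\frac14N(f),\qquad N(f)=\int_0^1\!\!\int_\R|T_rf|^4\,dx\,dr .
\]
Let $S_\lambda^{\dav}$ be the set of minimizers of $E$ under the constraint $\|f\|^2=\lambda>0$, taken in $X=L^2(\R)$ if $\dav=0$ and in $X=H^1(\R)$ if $\dav>0$. Its elements are the ground states, or dispersion managed solitons. For $\dav=0$ they are the extremizers of the Strichartz inequality $N(f)\le C\|f\|^4$.

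\begin{theorem}[Zero average dispersion]\label{thm:zero}
There is an even function $f_*$, with $\|f_*\|=1$ and $T_{1/2}f_*$ real, such that for every $\lambda>0$
\[
S_\lambda^0=\sqrt\lambda\,\cO,\qquad \cO=\{e^{i\alpha+i\xi x}f_*(x-y):\ \alpha,\xi,y\in\R\}.
\]
Moreover, $f_*$ is nondegenerate: for some $c>0$ and all $f$ with $\|f\|=1$,
\begin{equation}\label{eq:nondeg}
N(f_*)-N(f)\ge c\,\operatorname{dist}_{L^2}(f,\cO)^2 .
\end{equation}
\end{theorem}

\begin{theorem}[Positive average dispersion]\label{thm:pos}
There is $\eta_0>0$ such that for $0<\dav\le\eta_0\lambda$
\[
S_\lambda^{\dav}=\{e^{i\alpha}f(\cdot-y):\ \alpha,y\in\R\}
\]
for a single even function $f$ with $T_{1/2}f$ real.
\end{theorem}

\begin{corollary}[Orbital stability]\label{cor:stab}
Let $0\le\dav\le\eta_0\lambda$ and $f\in S_\lambda^{\dav}$. For every $\varepsilon>0$ there is $\varepsilon'>0$ such that a solution of \eqref{eq:GT} with $\|u(0)-f\|_X<\varepsilon'$ stays, for all times, within $\varepsilon$ in $X$ of the orbit of $f$. The orbit is taken under phase rotations and shifts, and also under boosts if $\dav=0$.
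\end{corollary}

\begin{remarks}
(i) The proof shows that $f_*$ is nearly Gaussian. The squared overlap of $T_{1/2}f_*$ with the normalized function $e^{-x^2/(2z)}$, $z=0.3012\ldots$, exceeds $0.98$.

(ii) We do not treat $\dav>\eta_0\lambda$, and $\eta_0$ is not explicit.

(iii) Theorem \ref{thm:zero} is not perturbative, and its proof uses numerical values of explicit sums and of matrices of size $7$. All are given by closed formulas, and the matrices are printed in Section \ref{sec:quad}. They were evaluated directly with five decimals, without interval arithmetic. The inequalities we use hold with margins well above the rounding errors.
\end{remarks}

\subsection{The connection to earlier work}
Ground states were constructed by Zharnitsky, Grenier, Jones and Turitsyn \cite{ZGJT} for $\dav>0$ and by Kunze \cite{Kunze} for $\dav=0$. For their smoothness and decay see \cite{Stan,EHL}. Stability of the set $S_\lambda^{\dav}$ is due to \cite{ZGJT,HKS}, and Choi, Hundertmark and Lee \cite{CHL} extended it to general nonlinearities and dispersion maps. These results do not prevent a solution from drifting along a continuum of different ground states. A uniqueness result for a related minimization problem is in \cite{Choi}. For the problem of Theorem \ref{thm:zero} even the symmetry of the ground state was open, and was conjectured in \cite{HHMV}.

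The usual route to uniqueness goes through positivity and oscillation theory. It is not available here, since the equation is nonlocal and its kernel changes sign. Instead we make rigorous the observation from optics that the soliton is close to a Gaussian \cite{LK,TBF}. Lens transforms and Hermite expansions were used for Strichartz functionals in \cite{DMR,WZ}, and the passage to $f\otimes f$ in Section \ref{sec:first} comes from \cite{HZ}. In those works the Gaussian is an exact critical point, whereas here it is not. We also rely on the following two results.
\begin{itemize}
\item[(C)] Every maximizing sequence for $N$ on the unit sphere of $L^2$ has, after shifts and boosts, a convergent subsequence \cite{HL}.
\item[(S)] For all $\dav\ge0$ and $\lambda>0$ the set $S_\lambda^{\dav}$ is nonempty and stable in $X$ under the global flow of \eqref{eq:GT} \cite{CHL}.
\end{itemize}

Section \ref{sec:exp} expands $N$ around the best Gaussian. Section \ref{sec:first} shows that every ground state has a sizeable overlap with it, and Section \ref{sec:quad} supplies the estimates on quadratic forms. In Section \ref{sec:unique} we use them to force all ground states into a small set on which the problem is convex. Positive average dispersion is treated in Section \ref{sec:pos}.

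\section{Expansion around a Gaussian}\label{sec:exp}
Let $L=1.915008\ldots$ solve $L=2\tanh L$, and put $z=1/\sinh L=0.30122\ldots$ and $\vartheta=\arctan z$. Let $h_n$ be the normalized Hermite functions, $g=h_0$, $u_n=\la h_n,u\ra$, $U_\theta h_n=e^{-in\theta}h_n$ and $c_n=4^{-n}\binom{2n}n$. Inner products are linear in the second entry.

We replace $f$ by $z^{1/4}(T_{1/2}f)(\sqrt z\,\cdot)$. This unitary map commutes with reflection and preserves the group generated by shifts, boosts and phases. The lens transform gives $|T_rf(x)|=\sqrt{\cos\theta}\,|U_\theta f(x\cos\theta)|$ for $\tan\theta=2r$. Hence $N$ becomes a constant multiple of
\[
\cN(f)=\frac{\sqrt{2\pi}}\pi\int_{-\pi/2}^{\pi/2}W(\theta)\|U_\theta f\|_{L^4}^4\,d\theta,\qquad
W(\theta)=\frac{\pi\,\mathbf 1_{\{|\theta|<\pi/2-\vartheta\}}}{2L\cos\theta},
\]
and $\cN(g)=1$. Set $\Lambda=\max_{\|f\|=1}\cN(f)$ and $\delta=\Lambda-1$.

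Extend $W$ with period $\pi$. Let $m_k$ and $m_k'$ be the means of $W(\phi-\frac\pi2)\cos2k\phi$ and $W(\phi-\frac\pi2)^2\cos2k\phi$. Elementary integration gives
\begin{gather*}
m_0=1,\qquad m_k=m_{k-1}-\frac{\cos(2k-1)\vartheta}{(2k-1)\cos\vartheta},\\
m_0'=\frac\pi{2L^2z},\quad m_1'=m_0'-\frac{\pi(\frac\pi2-\vartheta)}{L^2},\quad m'_{k+1}=2m_k'-m'_{k-1}+\frac{\pi\sin2k\vartheta}{L^2k}.
\end{gather*}
The choice of $L$ makes $m_1=0$. The first values are
\[\small
\begin{array}{c|rrrrrrr}
k&0&1&2&3&4&5&6\\\hline
m_k&1&0&-.22242&-.24491&-.17638&-.07502&.01965\\
m_k'&1.42198&.32698&-.29486&-.52226&-.46897&-.26189&-.01813
\end{array}
\]

Let $D(\zeta)=e^{\zeta a^*-\bar\zeta a}$ be the phase space translations, with $a=(x+\partial_x)/\sqrt2$. Write $\zeta=\sqrt s\,e^{i\phi}$, $d\nu=ds\,d\phi/2\pi$ and $\chi_{u,v}(\zeta)=\la u,D(\zeta)v\ra$. The functions $\chi_{h_j,h_k}$ are orthonormal in $L^2(\nu)$, and
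\[
\chi_{h_{n+j},h_j}=\sqrt{\tfrac{j!}{(n+j)!}}\,\zeta^n\,\mathsf L_j^{(n)}(s)\,e^{-s/2},\qquad \chi_{v,u}(\zeta)=\overline{\chi_{u,v}(-\zeta)},
\]
where $\mathsf L_j^{(n)}$ are the Laguerre polynomials \cite[Chapter 1]{Folland}. The Fourier transform of $|U_\theta f|^2$ is the restriction of $\chi_{f,f}$ to the line $\phi=\theta+\frac\pi2$. So Plancherel's theorem gives
\[
\cN(f)=\int w\,|\chi_{f,f}|^2\,d\nu,\qquad w=\frac{W(\phi-\frac\pi2)}{\sqrt{\pi s}} .
\]

Let $\cK=\{h_0,h_1\}^\perp$. For $u\in\cK$ put $\varphi_u=(\chi_{u,g}+\chi_{g,u})/\sqrt2$ and
\[
V(u)=\int w|\chi_{u,g}|^2d\nu,\quad S(u)=\int w|\varphi_u|^2d\nu,\quad P(u)=\int w^2|\varphi_u|^2d\nu,
\]
\[
H=V+S,\qquad \Delta(u)=\Lambda\|u\|^2-H(u).
\]
Define a self-adjoint Hilbert--Schmidt operator $Y_u$ on $\cK$, real linear in $u$, by
\[
\la v,Y_uv'\ra=2^{-1/2}\int w\,\overline{\varphi_u}\,\chi_{v,v'}\,d\nu .
\]
We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Let $b(u)=\sum b_n\re u_n$, where $b_{2k}=2^{-k}\sqrt{c_k}\,m_k$ and $b_n=0$ for odd $n$.

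We have $\chi_{g+u,g+u}=\chi_{g,g}+\sqrt2\varphi_u+\chi_{u,u}$. Also $\int w\chi_{g,g}\chi_{u,u}\,d\nu=V(u)$, since both are the same weighted integral of $|U_\theta g|^2|U_\theta u|^2$. Therefore the nonnegative function $\Phi(u)=\Lambda\|g+u\|^4-\cN(g+u)$ on $\cK$ equals
\begin{equation}\label{eq:Phi}
\Phi(u)=\delta-4b(u)+2\Delta(u)-4\la u,Y_uu\ra+\big[\Lambda\|u\|^4-\cN(u)\big].
\end{equation}

\begin{lemma}\label{lem:basic}
{\rm(i)} If $\Phi(v)=0$, then
\begin{align}
\delta+\Delta(v)&=3b(v)+\la v,Y_vv\ra,\label{eq:E0}\\
\Delta(v)&\le b(v)+3\la v,Y_vv\ra.\label{eq:E1}
\end{align}
{\rm(ii)} For $u,v\in\cK$ with $\|u\|=1$,
\[
\tfrac14\Phi''(v)[u,u]\ge\Delta(u)-2\|Y_v\|_2-2\|Y_u\|_2\sqrt{2\|v\|^2+2(\re\la v,u\ra)^2}-\Lambda\|v\|^2 .
\]
\end{lemma}
\begin{proof}
(i) The function $t\mapsto\Phi(tv)$ has a double zero at $t=1$. Its derivative shows that the bracket in \eqref{eq:Phi}, which is nonnegative, equals $b(v)-\Delta(v)+3\la v,Y_vv\ra$. This gives \eqref{eq:E1}, and inserting it in $\Phi(v)=0$ gives \eqref{eq:E0}.

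(ii) The cubic term contributes
\[
-2\la u,Y_vu\ra-2\tr Y_u\big(|u\ra\la v|+|v\ra\la u|\big),
\]
to which we apply the Cauchy--Schwarz inequality. For the quartic term we may assume $\|v\|=1$, by homogeneity. Let $\varsigma=\re\la v,u\ra$, and let $2h$ be the coefficient of $t^2$ in $\cN(v+tu)$. Then $4h\le\cN(v+u)+\cN(v-u)\le8\Lambda(1+\varsigma^2)$. So the contribution $\Lambda(1+2\varsigma^2)-h$ is at least $-\Lambda$.
\end{proof}

The functional $\cN$ is invariant under reflection and under $\cJ f(x)=\overline{f(-x)}$. Let $\cK_\pm=\{u\in\cK:\cJ u=\pm u\}$. Then $\cK_+$ is the real span of the $h_{2k}$ and $ih_{2k+1}$, $k\geq1$, and $\cK_-=i\cK_+$. Splitting further by parity gives four \emph{sectors}. The forms $V,S,P$ and $\|Y_u\|_2^2$ have no cross terms between different sectors.

In a sector we use real Hermite coordinates. Up to a constant phase, $\varphi_u$ is then the corresponding combination of the functions
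\[
\varphi_n^+=\sqrt{2s^n/n!}\;e^{-s/2}\cos n\phi\quad\text{or}\quad\varphi_n^-=\sqrt{2s^n/n!}\;e^{-s/2}\sin n\phi .
\]
With $l=|j-k|/2$ and $n=(j+k)/2$, the matrices of the three forms are
\begin{equation}\label{eq:mat}
V_{jk}=I_{jk}m_l,\qquad S^\pm_{jk}=I_{jk}(m_l\pm m_n),\qquad P^\pm_{jk}=J_{jk}(m_l'\pm m_n'),
\end{equation}
where
\[
I_{jk}=\frac{\Gamma(n+\frac12)}{\sqrt{\pi\,j!\,k!}},\qquad J_{jk}=\frac{\Gamma(n)}{\pi\sqrt{j!\,k!}} .
\]
Since $\varphi_u$ is orthogonal to all $\chi_{v,v'}$ with $v,v'\in\cK$, Bessel's inequality gives
\begin{equation}\label{eq:Bessel0}
2\|Y_u\|_2^2\le\|(w-R)\varphi_u\|_{L^2(\nu)}^2=P(u)-2RS(u)+R^2\|u\|^2\qquad(R\in\R).
\end{equation}

\begin{lemma}\label{lem:delta}
We have $\delta\ge0.0055$.
\end{lemma}
\begin{proof}
Take $u=(24h_2-68h_4-34h_6)/1000$. In units of $10^{-6}$, the values of $\|u\|^2,b,H,S,P$ are $6356$, $2897$, $3530$, $1726$, $679$. By \eqref{eq:Bessel0} with $R=\frac14$, $\|Y_u\|_2\le0.0104$. So
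\[
\cN(g+u)\ge1+4b(u)+2H(u)-4\|Y_u\|_2\|u\|^2\ge1.01838,
\]
while $\|g+u\|^4\le1.01276$.
\end{proof}

\section{A first bound on ground states}\label{sec:first}
Let $f$ be a maximizer of $\cN$ with $\|f\|=1$. Its Husimi function $Q(\zeta)=|\la D(\zeta)g,f\ra|^2$ is continuous and vanishes at infinity. After a shift and a boost we may assume that it attains its maximum $q$ at $\zeta=0$. Since
\[
Q(\zeta)=\Big|\sum_nf_n\bar\zeta^n/\sqrt{n!}\,\Big|^2e^{-s},
\]
the first and second order conditions at $0$ give $f_1=0$ and $\sqrt2|f_2|\le|f_0|$. Hence $f/f_0=g+v$ with
\begin{equation}\label{eq:centered}
v\in\cK,\qquad\Phi(v)=0,\qquad|v_2|^2\le\tfrac12,\qquad\|v\|^2=q^{-1}-1 .
\end{equation}
We call any $v$ obtained in this way \emph{centered}.

\begin{proposition}\label{prop:first}
We have $\Lambda\le1.15$, and every centered $v$ satisfies $\|v\|^2\le1.75$.
\end{proposition}
\begin{proof}
\emph{Step 1: a linear problem.} Expand
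\[
f(x)f(y)=\sum_{k,m\ge0}(-1)^mF_{km}\,h_k\Big(\frac{x+y}{\sqrt2}\Big)h_{2m}\Big(\frac{x-y}{\sqrt2}\Big),
\]
so that $\sum|F_{km}|^2=1$. The operator $U_\theta\otimes U_\theta$ commutes with rotations of the plane, and $h_{2m}(0)=(-1)^m\pi^{-1/4}\sqrt{c_m}$. Restricting to $x=y$ we get $\Lambda=\sum_k\|\cS F_{k\cdot}\|^2$, where
\[
\cS:\ell^2\to L^2(W\,d\theta/\pi),\qquad(\cS\xi)(\theta)=\sum_m\sqrt{c_m}\,\xi_me^{-2im\theta}.
\]
The kernel of $\cS\cS^*$ is $(1-e^{-2i(\theta-\theta')})^{-1/2}$. The substitution $r=z\tan\theta$, together with a unitary multiplier, turns $\cS\cS^*$ into an operator $B\geq0$ on $L^2(-1,1)$, and the function $1$ into a vector $\mathsf s$. They are given by
\[
B(r,r')=\frac{(i(r-r'))^{-1/2}}{2L\sqrt{2z}},\qquad\mathsf s(r)=\frac{(z+ir)^{-1/2}}{\sqrt{2L}} .
\]

\emph{Step 2: we claim that $B-0.3\,|\mathsf s\ra\la\mathsf s|\le0.8$.} To compute $\tr B^4$, rescale to $[0,1]$ and order the four integration variables. The eight orderings with three rises or three falls carry the phases $\pm i$ and cancel. The other sixteen contribute eight times each of
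\[
\frac12\iint_{0<u<v<1}\frac{du\,dv}{\sqrt{u(1-u)v(1-v)}}=\frac{\pi^2}4,\qquad
\frac12\iint_{0<u<v<1}\frac{du\,dv}{\sqrt{v(v-u)(1-u)}}=2\log2 .
\]
Hence
\[
\tr B^4=\frac{2\pi^2+16\log2}{16L^4z^2}<1.5792 .
\]

Next use the orthonormal basis $(-i)^n\sqrt{n+1/2}\,\mathsf P_n(r)$, with $\mathsf P_n$ the Legendre polynomials. Their generating function gives
\[
\mathsf s_n=\sqrt{2t/L}\;t^n/\sqrt{2n+1},\qquad t=\tanh(L/2).
\]
The identity $(ir)^{-1/2}=\pi^{-1/2}\int_0^\infty e^{-ir\sigma}\sigma^{-1/2}d\sigma$ and the Weber--Schafheitlin integral \cite[\S13.41]{Watson} give
\[
B_{jk}=\frac{2\sqrt2}{3L\sqrt z}\sqrt{(2j+1)(2k+1)}\;\alpha_{j+k}\,\alpha'_{|j-k|}.
\]
Here $\alpha_0=\alpha_0'=\alpha_1'=1$, $\alpha_1=\frac15$, $\alpha_{n+2}=\frac{2n+1}{2n+7}\alpha_n$ and $\alpha'_{n+2}=\frac{1-2n}{2n+5}\alpha_n'$.

We take test vectors with coordinates $y_n/\sqrt{2n+1}$. For $y=(1,0.93,0.55,0.17)$ the Rayleigh quotient of $B$ exceeds $1.076$. So the second eigenvalue of $B$ is at most $(1.5792-1.076^4)^{1/4}<0.7$. The same then holds for $B'=B-0.3\,|\mathsf s\ra\la\mathsf s|$.

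Now take $y=(1,1,0.47,-0.09,-0.33,-0.26)$, and call the vector $\xi$. Then $\|\xi\|^2=1.3969$ and
\[
B'\xi=(.7925,\ .4556,\ .1689,\ -.0277,\ -.0868,\ -.0587,\ -.0213,\ -.0080,\ -.0078,\ -.0059,\ \dots).
\]
The remaining entries have squares summing to less than $10^{-4}$. The Rayleigh quotient $\mathsf r$ of $B'$ at $\xi$ lies in $[0.791,0.792]$, and $\|(B'-\mathsf r)\xi\|^2<0.0006\|\xi\|^2$. Temple's inequality \cite[Theorem XIII.5]{RS} gives $B'\le0.792+0.0006/0.091<0.8$.

\emph{Step 3: conclusion.} Let $\Pi$ be the projection onto the coordinate $m=0$. Step 2 says $\cS(1-0.3\Pi)\cS^*\le0.8$, which is equivalent to $\cS^*\cS\le0.8+\frac{12}{35}\Pi$. Thus
\[
\Lambda\le0.8+\tfrac{12}{35}\,p,\qquad p=\sum_k|F_{k0}|^2\leq1 .
\]
So $\Lambda\le1.15$, and $p\ge0.599$ by Lemma \ref{lem:delta}.

The function $Q(\zeta)^2$ is the Husimi function of $\sum_kF_{k0}h_k$ at $\sqrt2\zeta$. Hence $p=2\int Q^2d\nu$. Nicola and Tilli \cite[Lemma 3.2 and Proposition 3.3]{NT} proved that the decreasing rearrangement of $Q$ with respect to $\nu$ is locally absolutely continuous and satisfies $(Q^*)'+Q^*\ge0$. Equivalently,
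\[
\nu(Q>t)=\log(q/t)+G(t)\qquad(0<t<q)
\]
with $G\ge0$ nonincreasing. From $\int Q\,d\nu=1$ we get $\int_0^qG=1-q$. Chebyshev's integral inequality then gives
\[
p=4\int_0^qt\,\nu(Q>t)\,dt\le q^2+2q(1-q)=1-(1-q)^2 .
\]
So $1-q\le\sqrt{0.401}$, and $\|v\|^2\le1.75$ by \eqref{eq:centered}.
\end{proof}

\section{Quadratic estimates}\label{sec:quad}
We use three sets of parameters.
\[
\begin{array}{c|cccccc}
&\kappa_+&\kappa_-&\gamma&(a_2,a_3,a_4)&\mu&\varrho\\\hline
\mathrm{I}&1.2&0.48&0.10&(0,0,0)&0&0.011\\
\mathrm{II}&1.2&0.72&0.16&(0.5,0,0)&0&0.017\\
\mathrm{III}&2&1.2&0.21&(0.5,0.25,0.45)&0.13&0.021
\end{array}
\]
In each case put $\beta_2=\mu+a_2/(4\kappa_+)$, $\beta_j=a_j/(4\kappa_+)$ for $j=3,4$, and $\beta_j=0$ for $j>4$. Let
\[
\rho(u)=3b(u)+\sum_{j=2}^4a_j\la h_j,Y_uh_j\ra .
\]
The Laguerre integral $\int_0^\infty s^{\alpha-1}e^{-s}\mathsf L_j^{(0)}(s)\,ds=\Gamma(\alpha)(1-\alpha)_j/j!$ shows that $\rho(u)=\sum\rho_n\re u_n$, with
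\[
\rho_n=b_n\Big(3+\sum_{j=2}^4\frac{a_j}{j!}\Big(\frac{1-n}2\Big)_j\Big).
\]
Here $(\cdot)_j$ is the rising factorial. In particular $\rho$ vanishes outside the even $+$ sector.

\begin{proposition}\label{prop:quad}
In each of the three cases, every $u=u_++u_-$ with $u_\pm\in\cK_\pm$ satisfies
\[
\|u\|^2-H(u)\ge2\kappa_+\|Y_{u_+}\|_2^2+2\kappa_-\|Y_{u_-}\|_2^2+\gamma\|u\|^2-\sum_j\beta_j|u_j|^2+\rho(u)-\varrho .
\]
\end{proposition}

We work in one sector at a time, so all indices below are at least $2$ and have the parity of that sector. Set $R_+=\frac14$ and $R_-=\frac5{12}$. For $0\le\kappa\le\bar\kappa:=1/(2R_\pm)$ let
\[
M_\kappa=H+\kappa(P-2R_\pm S+R_\pm^2).
\]
This is a convex combination of $M_0=H$ and $M_{\bar\kappa}=V+\bar\kappa P+1/(4\bar\kappa)$. Note that $\bar\kappa$ is the value of $\kappa_\pm$ in case III.

\begin{lemma}\label{lem:tail}
For $j\ge16$ we have $\sum_k|(M_\kappa)_{jk}|\le0.755$.
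\end{lemma}
\begin{proof}
We have $I_{jk}=|\la h_j,\sqrt2e^{-x^2}h_k\ra|$. So Mehler's formula gives
\[
\sum_kI_{jk}^2\le2\la h_j,e^{-2x^2}h_j\ra=\frac2{\sqrt3}\sum_{i=0}^j(-3)^{-i}c_ic_{j-i}\le1.011\,c_j\qquad(j\ge14),
\]
where we kept three terms of the alternating sum. Log-convexity of $\Gamma$ gives $J_{jk}^2\le I_{j-2,k}I_{jk}/(\pi\sqrt{j(j-1)})$. Hence $\sum_kJ_{jk}^2\le0.00301$ for $j\ge16$. For these $j$ we also have $I_{jj}=c_j\le0.14$ and $I_{j,j-2}^2+I_{j,j+2}^2\ge1.87c_j^2$, and the index $n$ in \eqref{eq:mat} is at least $9$.

Parseval's identity for $W$ and $W^2$ gives
\[
2\sum_{l\ge1}m_l^2<0.4221,\qquad\sum_{l\in\mathbb Z}m_l'^2<4.472,\qquad\sum_{n\ge9}m_n^2<0.0466,\qquad\sum_{n\ge9}m_n'^2<0.369 .
\]
Using $m_1=0$ and the Cauchy--Schwarz inequality, we obtain
\begin{gather*}
\sum_k|V_{jk}|\le c_j+0.65\sqrt{1.011c_j-2.87c_j^2}\le0.33,\\
\sum_kI_{jk}|m_n|\le0.082,\qquad\sum_k|P_{jk}|\le0.15 .
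\end{gather*}
So the row sums of $H$ are at most $0.742$. Those of $M_{\bar\kappa}$ are at most $0.755$ in the $+$ sectors and $0.719$ in the $-$ sectors.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quad}]
It suffices to treat the even sectors in all three cases and the odd sectors in case III. Indeed, in the odd sectors case III implies the other two, because $0.21-\beta_3>0.16$.

\emph{Step 1: improving \eqref{eq:Bessel0}.} The functions $\varphi_n^\pm$ and $(n+1)^{-1/2}(n+1-s)\varphi_n^\pm$ are combinations of $\chi_{h_j,h_k}$ with $\min(j,k)\le1$. So they too are orthogonal to all $\chi_{v,v'}$ with $v,v'\in\cK$. They are orthonormal, except that for $n=0$ only the sign $+$ occurs and the functions must be divided by $\sqrt2$.

We use those with $0\le n\le6$ and $n$ of the parity of the sector. Their inner products with $(w-R_\pm)\varphi_u$ form a vector $\ell u$, where $\ell$ is the matrix with rows
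\[
\big(S_{nk}^\pm-R_\pm\delta_{nk}\big)_k\qquad\text{and}\qquad\Big(\frac{n+1-k}{2\sqrt{n+1}}\,S^\pm_{nk}\Big)_k,
\]
divided by $\sqrt2$ if $n=0$. In the odd $+$ sector we do not need them and set $\ell=0$. Bessel's inequality gives
\[
H(u)+2\kappa\|Y_u\|_2^2\le\la u,M_\kappa u\ra-\kappa|\ell u|^2 .
\]

\emph{Step 2: removing the high modes.} Write $u=u'+u''$, where $u'$ contains the seven coordinates with index at most $15$. Then $|\ell u|^2\ge\frac{19}{20}|\ell u'|^2-19|\ell u''|^2$.

For fixed $j$ the terms of the following sums over $k$ decay geometrically, since $I_{j,k+2}/I_{jk}$ and $J_{j,k+2}/J_{jk}$ tend to $\frac12$. Direct summation shows three things.
\begin{itemize}
\item The squares of the entries of $\ell$ with $k\ge16$ sum to less than $0.0004$.
\item In all three cases, $\sum_{k\ge16}\rho_k^2<0.007^2$.
\item For the matrices $M_\kappa$ that occur, the seven sums $\sum_{k\ge16}|(M_\kappa)_{jk}|$ with $j\le15$ are bounded by the entries of
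\[
e=\operatorname{diag}(0.006,\ 0.012,\ 0.028,\ 0.07,\ 0.14,\ 0.2,\ 0.2).
\]
\end{itemize}
Let $N_\kappa$ be the $7\times7$ block of $M_\kappa-\frac{19}{20}\kappa\,\ell^{\mathsf T}\ell$. Apply $2|u_ju_k|\le u_j^2+u_k^2$ to all entries of $M_\kappa$ outside this block. With Lemma \ref{lem:tail} we get
\[
H(u)+2\kappa\|Y_u\|_2^2\le\la u',(N_\kappa+e)u'\ra+0.775\,|u''|^2 .
\]

It remains to show that the matrix
\[
A=1-\gamma-N_{\kappa_\pm}-e+\operatorname{diag}(\beta_j)
\]
is positive definite and that, in the even $+$ sector,
\begin{equation}\label{eq:varrho}
\tfrac14\la\rho',A^{-1}\rho'\ra+\frac{0.007^2}{4(0.225-\gamma)}\le\varrho ,
\end{equation}
where $\rho'=(\rho_2,\rho_4,\dots,\rho_{14})$.

\emph{Step 3: the finite matrices.} We have $N_\kappa=(1-\kappa/\bar\kappa)N_0+(\kappa/\bar\kappa)N_{\bar\kappa}$. In units of $10^{-4}$, formula \eqref{eq:mat} gives the following upper triangles.

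Even $-$ sector, $N_0$ and $N_{\bar\kappa}$:
\[
\left(\begin{smallmatrix}
8334&663&-464&-431&-224&-80&-13\\
&5951&169&-767&-648&-338&-111\\
&&4467&-163&-852&-664&-324\\
&&&3721&-157&-717&-553\\
&&&&3439&2&-553\\
&&&&&3292&95\\
&&&&&&3081
\end{smallmatrix}\right)
\quad
\left(\begin{smallmatrix}
8819&972&-311&-354&-209&-84&-18\\
&6403&473&-540&-536&-301&-107\\
&&4796&46&-677&-583&-302\\
&&&4558&-19&-499&-419\\
&&&&4247&38&-390\\
&&&&&4127&113\\
&&&&&&3999
\end{smallmatrix}\right)
\]
Even $+$ sector, $N_0$ and $N_{\bar\kappa}$:
\[
\left(\begin{smallmatrix}
6666&-663&-1074&-587&-201&-23&27\\
&4986&-169&-702&-460&-183&-28\\
&&4556&163&-526&-459&-246\\
&&&4134&157&-577&-556\\
&&&&3609&-2&-668\\
&&&&&3156&-95\\
&&&&&&2897
\end{smallmatrix}\right)
\quad
\left(\begin{smallmatrix}
8128&-360&-1185&-733&-284&-40&36\\
&5201&-148&-749&-511&-202&-26\\
&&4708&288&-428&-420&-234\\
&&&4440&347&-396&-456\\
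&&&&3984&181&-483\\
&&&&&3553&68\\
&&&&&&3305
\end{smallmatrix}\right)
\]
Odd $-$ and odd $+$ sectors, $N_{\bar\kappa}$:
\[
\left(\begin{smallmatrix}
7479&760&-414&-454&-263&-101&-16\\
&5511&211&-635&-581&-314&-101\\
&&4846&7&-537&-455&-232\\
&&&4371&6&-439&-379\\
&&&&4198&98&-340\\
&&&&&4081&126\\
&&&&&&3919
\end{smallmatrix}\right)
\quad
\left(\begin{smallmatrix}
6284&-202&-867&-549&-208&-30&26\\
&5188&303&-440&-399&-202&-58\\
&&4796&445&-359&-431&-272\\
&&&4289&293&-445&-502\\
&&&&3769&118&-492\\
&&&&&3415&67\\
&&&&&&3246
\end{smallmatrix}\right)
\]
In the same units, $\rho'$ is
\begin{align*}
\mathrm I:&\quad(0,-1022,-513,-173,-35,4,9),\\
\mathrm{II}:&\quad(0,-1085,-674,-299,-81,13,35),\\
\mathrm{III}:&\quad(0,-1094,-657,-275,-74,14,47).
\end{align*}

We apply Gaussian elimination to $A$, starting from the last row. In each of the eight cases the first five pivots exceed $0.17$. The other two are as follows.
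\[\small
\begin{array}{l|cc|cc|cccc}
&\multicolumn{2}{c|}{\mathrm I}&\multicolumn{2}{c|}{\mathrm{II}}&\multicolumn{4}{c}{\mathrm{III}}\\
&\text{even}-&\text{even}+&\text{even}-&\text{even}+&\text{even}-&\text{even}+&\text{odd}-&\text{odd}+\\\hline
\text{pivot }6&.248&.354&.172&.289&.147&.276&.188&.240\\
\text{pivot }7&.004&.089&.019&.123&.014&.080&.011&.136\\
\frac14\la\rho',A^{-1}\rho'\ra&&.0105&&.0159&&.0190&&
\end{array}
\]
All pivots are positive, and \eqref{eq:varrho} holds.
\end{proof}

\section{Uniqueness for zero average dispersion}\label{sec:unique}
We first show that all centered $v$ lie in a small convex set.

\begin{proposition}\label{prop:small}
Every centered $v=v_++v_-$ satisfies $\|v\|^2\le0.0153$ and $\|Y_{v_+}\|_2\le0.023$.
\end{proposition}
\begin{proof}
Put $\tau=\|v\|^2$ and $y_\pm=\|Y_{v_\pm}\|_2$. Split $|v\ra\la v|=\sigma_++\sigma_-$, where
\[
\sigma_+=|v_+\ra\la v_+|+|v_-\ra\la v_-|,\qquad\sigma_-=|v_+\ra\la v_-|+|v_-\ra\la v_+| .
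\]
The operators $\sigma_+$ and $Y_{v_+}$ commute with $\cJ$, while $\sigma_-$ and $Y_{v_-}$ anticommute with it. Hence
\[
\la v,Y_vv\ra=\tr Y_{v_+}\sigma_++\tr Y_{v_-}\sigma_-,\qquad\|\sigma_+\|_2^2+\|\sigma_-\|_2^2=\tau^2 .
\]
Since $\la v_+,v_-\ra$ is imaginary, $\|\sigma_-\|_2^2\le2\|v_+\|^2\|v_-\|^2\le\tau^2/2$.

Subtract $\sum a_j|h_j\ra\la h_j|$ from $\sigma_+$ and apply the Cauchy--Schwarz inequality to both traces. Because $\kappa_+\ge\kappa_-$, this gives
\begin{equation}\label{eq:cubic}
3b(v)+\la v,Y_vv\ra\le\rho(v)+2\kappa_+y_+^2+2\kappa_-y_-^2+K\tau^2+\sum_j\frac{a_j^2-2a_j|v_j|^2}{8\kappa_+},
\end{equation}
where $K=(\kappa_+^{-1}+\kappa_-^{-1})/16$.

Combine \eqref{eq:cubic} with \eqref{eq:E0}, Proposition \ref{prop:quad} and $|v_2|^2\le\frac12$. We obtain
\[
(\gamma+\delta)\tau-K\tau^2\le\varrho+\frac\mu2+\sum_j\frac{a_j^2}{8\kappa_+}-\delta .
\]
Since $\delta\ge0.0055$, the three cases give
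\begin{align*}
0.1055\,\tau-0.1823\,\tau^2&\le0.0055,\\
0.1655\,\tau-0.1389\,\tau^2&\le0.0376,\\
0.2155\,\tau-0.0834\,\tau^2&\le0.1127 .
\end{align*}
These fail on $[0.06,0.5]$, $[0.5,0.75]$ and $[0.75,1.75]$, respectively. By concavity it is enough to check the endpoints. So Proposition \ref{prop:first} yields $\tau<0.06$.

From now on we use case I only. By scaling $u$, it gives for every $t\ge0$
\begin{equation}\label{eq:scaled}
\Delta(u)\ge0.1055\|u\|^2+2.4\|Y_{u_+}\|_2^2+0.96\|Y_{u_-}\|_2^2+t\,b(u)-0.011\,t^2/9 .
\end{equation}
As in \eqref{eq:cubic}, for $t'>0$ we have $t'\la v,Y_vv\ra\le2.4y_+^2+0.96y_-^2+0.1823\,t'^2\tau^2$.

Use the average of \eqref{eq:E0} and \eqref{eq:E1} with $t=t'=2$. Then use \eqref{eq:E1} with $t=1$ and $t'=3$. We get
\[
0.1055\,\tau-0.7292\,\tau^2\le0.00214,\qquad0.1055\,\tau-1.641\,\tau^2\le0.001223 .
\]
The first fails on $[0.025,0.06]$ and the second on $[0.0153,0.025]$. Hence $\tau<0.0153$.

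Finally, $3\la v,Y_vv\ra\le3y_+\tau+0.96y_-^2+1.18\tau^2$. So \eqref{eq:E1} and \eqref{eq:scaled} with $t=1$ give
\[
2.4y_+^2\le0.001223+(3y_+-0.087)\tau .
\]
If $y_+>0.029$, this implies $2.4y_+^2<0.046y_+$, which is absurd. So the last term is nonpositive, and $y_+\le0.023$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Consider the convex set
\[
\mathcal C=\{v\in\cK_+:\ \|v\|^2\le0.0153,\ \|Y_v\|_2\le0.023\}.
\]
Let $v\in\mathcal C$, and let $u$ be a unit vector in $\cK_+$ or in $\cK_-$. In the second case $\re\la v,u\ra=0$. Apply Lemma \ref{lem:basic}(ii) and \eqref{eq:scaled} with $t=0$, and complete the square in $\|Y_u\|_2$. This gives
\begin{equation}\label{eq:convex}
\tfrac14\Phi''(v)[u,u]\ge0.1055-0.046-\Big(1.15+\max\Big\{\frac4{2.4},\frac2{0.96}\Big\}\Big)\,0.0153>0.009 .
\end{equation}
There are no cross terms between $\cK_+$ and $\cK_-$, since $\Phi\circ\cJ=\Phi$ and $\cJ v=v$. So $\Phi''(v)$ is positive definite on $\cK$.

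Now let $v=v_++v_-$ be centered. Then $v_+\in\mathcal C$ by Proposition \ref{prop:small}. The polynomial $t\mapsto\Phi(v_++tv_-)$ is even, so
\[
0=\Phi(v)=\Phi(v_+)+\tfrac12\Phi''(v_+)[v_-,v_-]+\big[\Lambda\|v_-\|^4-\cN(v_-)\big].
\]
All three terms are nonnegative, and \eqref{eq:convex} forces $v_-=0$. Thus every centered $v$ is a zero of $\Phi$ in $\mathcal C$. On $\mathcal C$ the function $\Phi$ is nonnegative and strictly convex, so it has at most one zero.

Maximizers exist by (C). Hence there is exactly one centered $v_*$, and all maximizers lie on one orbit. The reflection of $v_*$ is also centered, so $v_*$ is even. Being in $\cK_+$, it is then real. Undoing the change of variables of Section \ref{sec:exp} gives $f_*$. Other masses follow by homogeneity.

It remains to prove \eqref{eq:nondeg}. Put $h_*=(g+v_*)/\|g+v_*\|$ and
\[
\Sigma=\{h:\ \|h\|=1,\ \la g,h\ra>0,\ \la h_1,h\ra=0\}.
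\]
The derivative of $\zeta\mapsto\la h_1,D(\zeta)(g+v_*)\ra$ at $0$ is $\zeta-\sqrt2\,v_{*,2}\,\bar\zeta$, which is invertible. By the implicit function theorem, a unit vector near the orbit of $h_*$ can be moved by a shift, a boost and a phase to a point of $\Sigma$ near $h_*$. For such points \eqref{eq:convex} gives
\begin{equation}\label{eq:slice}
\Lambda-\cN(h)\ge c\,\|h-h_*\|^2 .
\end{equation}
Outside any neighborhood of the orbit, $\Lambda-\cN$ is bounded below by a positive constant, by (C). This proves \eqref{eq:nondeg}.
\end{proof}

\section{Positive average dispersion and orbital stability}\label{sec:pos}
\begin{proof}[Proof of Theorem \ref{thm:pos}]
In the variables of Section \ref{sec:exp} we minimize $\mathcal E(f)=\eta\|f'\|^2-\cN(f)$ on the unit sphere, where $\eta$ is a fixed multiple of $\dav/\lambda$. Minimizers exist by (S).

Since $H^1$ is dense in $L^2$, $\min\mathcal E\to-\Lambda$ as $\eta\to0$. So, uniformly over all minimizers $f$, we have $\eta\|f'\|^2\to0$ and $\cN(f)\to\Lambda$. By \eqref{eq:nondeg}, after a shift and a phase rotation every minimizer has the form $e^{i\xi x}h$, with $h\in\Sigma$ and $\|h-h_*\|=o(1)$.

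Let $e^{i\xi x}h$ and $e^{i(\xi+\xi')x}(h+u)$ be two minimizers of this form, and put $\mathsf p=-i\partial_x+\xi$. Minimality with respect to $\xi$ gives $\la h,\mathsf ph\ra=0$. The Euler--Lagrange equation reads
\[
2\eta\re\la\mathsf ph,\mathsf pu\ra+2\omega\re\la h,u\ra=\cN'(h)u,\qquad\omega=2\cN(h)-\eta\|\mathsf ph\|^2=2\Lambda+o(1).
\]
Using also $2\re\la h,u\ra=-\|u\|^2$, we find that the difference of the two energies is
\begin{multline*}
0=\eta\Big[\xi'^2(1-\|u\|^2)+4\xi'\re\la\mathsf ph,u\ra+\|(\mathsf p+\xi')u\|^2\Big]\\
+\omega\|u\|^2-\tfrac12\cN''(h)[u,u]+O(\|u\|^3).
\end{multline*}

For small $\eta$ the first line is at least
\[
\tfrac\eta4\xi'^2-8\eta\|\mathsf ph\|^2\|u\|^2=\tfrac\eta4\xi'^2-o(1)\|u\|^2 .
\]
By \eqref{eq:slice}, the form $2\Lambda\|u\|^2-\frac12\cN''(h_*)[u,u]$ is at least $c\|u\|^2$ on the tangent space of $\Sigma$ at $h_*$. Our $u$ lies within $o(1)\|u\|$ of that space. So the second line is at least $(c-o(1))\|u\|^2$. Hence $u=0$ and $\xi'=0$ when $\eta$ is small.

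Thus the pair $(h,\xi)$ is unique. Reflection and complex conjugation send it to $(h(-\cdot),-\xi)$ and $(\bar h,-\xi)$, which are again such pairs. So $\xi=0$, and $h$ is even and real.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
By Theorems \ref{thm:zero} and \ref{thm:pos}, the stable set in (S) is the orbit of $f$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{CHL} M.-R.~Choi, D.~Hundertmark, and Y.-R.~Lee, \textit{Well-posedness of dispersion managed nonlinear Schr\"odinger equations.} J. Math. Anal. Appl. \textbf{522} (2023); arXiv:2003.09076.
\bibitem{Choi} Choi et al., \textit{Uniqueness of a minimizer for a variational problem related to the dispersion managed nonlinear Schr\"odinger equation} (2023), as cited in \cite{HHMV}.
\bibitem{DMR} T.~Duyckaerts, F.~Merle, and S.~Roudenko, \textit{Maximizers for the Strichartz norm for small solutions of mass-critical NLS.} arXiv:1007.0297.
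\bibitem{EHL} M.~B.~Erdo\u gan, D.~Hundertmark, and Y.-R.~Lee, \textit{Exponential decay of dispersion managed solitons for vanishing average dispersion.} Math. Res. Lett. \textbf{18} (2011).
\bibitem{Folland} G.~B.~Folland, \textit{Harmonic Analysis in Phase Space.} Princeton University Press, 1989.
\bibitem{GT} I.~Gabitov and S.~K.~Turitsyn, \textit{Averaged pulse dynamics in a cascaded transmission system with passive dispersion compensation.} Opt. Lett. \textbf{21} (1996), 327--329.
\bibitem{HHMV} S.~Herr, D.~Hundertmark, J.~L.~Marzuola, and T.~Van Hoose, \textit{On analyticity of solitons for the periodic dispersion-managed nonlinear Schr\"odinger equation.} arXiv:2609.07535.
\bibitem{HKS} D.~Hundertmark, P.~Kunstmann, and R.~Schnaubelt, \textit{Stability of dispersion managed solitons for vanishing average dispersion.} Arch. Math. \textbf{104} (2015), 283--288.
\bibitem{HL} D.~Hundertmark and Y.-R.~Lee, \textit{On non-local variational problems with lack of compactness related to non-linear optics.} J. Nonlinear Sci. \textbf{22} (2012), 1--38.
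\bibitem{HZ} D.~Hundertmark and V.~Zharnitsky, \textit{On sharp Strichartz inequalities in low dimensions.} Int. Math. Res. Not. (2006), Art. ID 34080.
\bibitem{Kunze} M.~Kunze, \textit{On a variational problem with lack of compactness related to the Strichartz inequality.} Calc. Var. Partial Differential Equations \textbf{19} (2004), 307--336.
\bibitem{LK} T.~I.~Lakoba and D.~J.~Kaup, \textit{Hermite--Gaussian expansion for pulse propagation in strongly dispersion managed fibers.} Phys. Rev. E \textbf{58} (1998), 6728--6741.
\bibitem{NT} F.~Nicola and P.~Tilli, \textit{The Faber--Krahn inequality for the short-time Fourier transform.} Invent. Math. \textbf{230} (2022), 1--30; arXiv:2106.03423.
\bibitem{RS} M.~Reed and B.~Simon, \textit{Methods of Modern Mathematical Physics IV.} Academic Press, 1978.
\bibitem{Stan} M.~Stanislavova, \textit{Regularity of ground state solutions of dispersion managed nonlinear Schr\"odinger equations.} J. Differential Equations \textbf{210} (2005), 87--105.
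\bibitem{TBF} S.~K.~Turitsyn, B.~Bale, and M.~P.~Fedoruk, \textit{Dispersion-managed solitons in fibre systems and lasers.} Phys. Rep. \textbf{521} (2012), 135--203.
\bibitem{Watson} G.~N.~Watson, \textit{A Treatise on the Theory of Bessel Functions.} 2nd ed., Cambridge University Press, 1944.
\bibitem{WZ} C.~E.~Wayne and V.~Zharnitsky, \textit{Critical points of Strichartz functional.} arXiv:1712.07239.
\bibitem{ZGJT} V.~Zharnitsky, E.~Grenier, C.~K.~R.~T.~Jones, and S.~K.~Turitsyn, \textit{Stabilizing effects of dispersion management.} Phys. D \textbf{152--153} (2001), 794--817.
\end{thebibliography}
\end{document}
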